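\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\FF}{\mathbb F}
\newcommand{\NN}{\mathbb N}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\BB}{\mathbf B}
\newcommand{\matrM}[1]{\mathbf{M}_{#1}}
\newcommand{\vn}{\mathbin{\overline\otimes}}
\newcommand{\op}{\mathrm{op}}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Semiprojectivity of reduced group $C^*$-algebras}
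\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the reduced $C^*$-algebra of a countable group is semiprojective if and only if the group is virtually cyclic.
In particular the only $C^*$-stable amenable groups are the virtually cyclic ones.
The reduced $C^*$-algebra of a non-amenable group is not even weakly semiprojective.
We also show that every exact weakly semiprojective $C^*$-algebra is nuclear.
\end{abstract}

\tableofcontents

\section{Introduction}

Operators which nearly satisfy a system of equations need not be near operators which satisfy it.
The best known example is Voiculescu's pair of almost commuting unitary matrices (\cite{Vo}).
When approximate solutions can always be corrected, the $C^*$-algebra defined by the equations is called weakly semiprojective.
When the correction can also be made without disturbing a quotient in which the equations already hold, the algebra is called semiprojective (\cite{Bl}).
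Both properties are rare, and the algebras having them are known only within a few classes, such as the commutative one (\cite{ST}).

Eilers, Shulman and S\o rensen \cite{ESS} brought these questions to discrete groups.
They call $G$ (weakly) $C^*$-stable if the full algebra $C^*(G)$ is (weakly) semiprojective, and they prove that finitely generated virtually free groups are $C^*$-stable.
Their paper ends with a list of problems, of which the first and the last ask the following.
\begin{itemize}
\item Is every $C^*$-stable group finitely generated and virtually free?
\item Is there a non-amenable $G$ whose reduced algebra $C^*_r(G)$ is semiprojective, or has one of the weaker stability properties?
\end{itemize}

Much has been learned since then about approximate representations by matrices, see \cite{Da, Wi, FW, LuS}.
Less is known about these two problems.
For virtually abelian and for torsion-free 2-step nilpotent groups, assumed finitely generated, the first was answered in \cite{ESS}.
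Dadarlat's obstruction \cite{Da} excludes amenable groups with rational cohomology in some positive even degree.
It says nothing about, for instance, solvable Baumslag-Solitar groups $\mathsf{BS}(1,n)$ with $n>1$.
For the second problem, the argument in \cite{ESS} applies when $C^*_r(G)$ is MF.
That is a deep theorem already for free groups (\cite{HT}), and it is known for some further classes, such as limit groups (\cite{LM}).

In this paper we settle the first problem for all amenable groups, and the second for both semiprojectivity and weak semiprojectivity.
For a countable group $G$ we prove:
\begin{itemize}
\item \emph{If $G$ is not amenable, then $C^*_r(G)$ is not weakly semiprojective} (Theorem \ref{nonamenable}).
\item \emph{If $G$ is amenable, then $G$ is $C^*$-stable if and only if it is virtually cyclic} (Theorem \ref{amenable}).
\end{itemize}
Here finite groups count as virtually cyclic.
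Together the two results say that \emph{$C^*_r(G)$ is semiprojective exactly when $G$ is virtually cyclic}.
No finiteness, exactness or approximation property of $G$ is assumed.
The method is not limited to groups, and it also gives:
\begin{itemize}
\item \emph{Every separable, exact, weakly semiprojective $C^*$-algebra is nuclear} (Theorem \ref{exact}).
\end{itemize}
Exactness cannot be dropped, as $C^*(\FF_2)$ shows.
The first problem remains open for non-amenable groups.

The non-amenable case rests on two statements.
The first is that a completely positive map from a weakly semiprojective algebra into a free group factor always extends to $\BB(H)$.
It is proved by combining the Pytlik-Szwarc deformation \cite{PS} with a homotopy lifting argument.
The second is a construction of maps into free group factors which cannot extend.
It is a free probability analogue of the way Gaboriau and Lyons \cite{GL} find a free group in the percolation of Pak and Smirnova-Nagnibeda \cite{PSN}.
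In the amenable case a Fredholm index bounds the first Betti numbers of finite index subgroups.
This makes finite-dimensional representations so rigid that $K$-homology can finish the proof.

\section{Preliminaries}

\subsection{Semiprojectivity}

\begin{definition}
A separable $C^*$-algebra $A$ is \emph{semiprojective} if each $*$-homomorphism $A\to B/\overline{\bigcup_k I_k}$, where $(I_k)$ is an increasing sequence of ideals, lifts to some $B/I_k$.
It is \emph{weakly semiprojective} if each $*$-homomorphism $A\to\prod B_n/\bigoplus B_n$ lifts to $\prod B_n$.
\end{definition}

Since $A$ is separable, it does not matter whether the targets are required to be separable.
In the second definition, the coordinates of a lift of a unital map are eventually unital.
Semiprojectivity implies weak semiprojectivity.
The latter passes to unitizations and to matrix algebras over unital algebras: one lifts the unit or the matrix units and works in a corner.

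The next two lemmas are well known, cf.\ \cite{Bl, Bl2}.
Paths of $*$-homomorphisms are always point-norm continuous.

\begin{lemma}\label{paths}
Let $A$ be semiprojective, and let $\phi_n,\psi_n\colon A\to B_n$ be $*$-homomorphisms with $\|\phi_n(a)-\psi_n(a)\|\to0$ for all $a$.
Then for large $n$ there are paths $(\phi_{n,t})_{t\in[0,1]}$ from $\phi_n$ to $\psi_n$ such that $\sup_t\|\phi_{n,t}(a)-\phi_n(a)\|\to 0$ for all $a$.
\end{lemma}
\begin{proof}
Let $B\subseteq\prod C([0,1],B_n)$ consist of the sequences whose oscillation tends to $0$, and let $I_k=\bigoplus_{n\le k}C_0((0,1),B_n)$.
Evaluation at the endpoints identifies $B/\overline{\bigcup I_k}$ with the algebra of bounded sequences $(x_n,y_n)$ with $\|x_n-y_n\|\to0$.
Lift $(\phi_n,\psi_n)_n$ to some $B/I_k$.
\end{proof}

\begin{lemma}\label{fg}
If $A$ is unital, nuclear and semiprojective, and satisfies the UCT, then $KK(A,\CC)$ is finitely generated.
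\end{lemma}
\begin{proof}
Let $B$ be the stable UCT Kirchberg algebra with $K_*(B)\cong K_*(A)$.
It is an inductive limit of algebras with finitely generated $K$-theory, and the isomorphism is induced by a $*$-homomorphism $A\to B$ (\cite[Sections 8.2 and 8.4]{Ro}).
By \cite[Theorem 3.1]{Bl} this map is homotopic to one factoring through a finite stage.
Hence $K_*(A)$ is finitely generated, and the UCT gives the claim.
\end{proof}

\subsection{Extendible maps}

We write ucp for unital completely positive.

\begin{definition}
Let $A\subseteq\BB(H)$ be a unital $C^*$-subalgebra and $P$ a von Neumann algebra.
A ucp map $A\to P$ is \emph{extendible} if it extends to a ucp map $\BB(H)\to P$.
\end{definition}

By Arveson's extension theorem this does not depend on the embedding of $A$.
A map which factors by ucp maps through an injective von Neumann algebra is extendible.
By compactness, a point-ultraweak limit of extendible maps is extendible.

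A tracial von Neumann algebra $(N,\tau)$ is one with a faithful normal tracial state, and $E_B$ denotes the trace preserving expectation onto a subalgebra $B$.
If $\Theta\colon C\to N$ is ucp, then the left and right actions on $L^2(N)$ show that
\begin{equation}\label{state}
c\otimes y^{\op}\mapsto\tau(\Theta(c)y)\quad\text{is a state on } C\otimes_{\max}N^{\op}.
\end{equation}
We refer to \cite{BO} for standard facts on nuclearity and exactness.

\subsection{Free Poisson elements}\label{poisson}

We use free cumulants $\kappa_n$ and non-crossing partitions $NC(n)$ as in \cite{NS}.
A positive element is \emph{free Poisson of rate $h$} if all its free cumulants equal $h$.
The rates of free summands add.

Let $(M,\tau)$ be tracial and let $J$ be a finite set.
Put
\[
\mathcal F=\bigoplus_{\mu}L^2(M)^{\otimes(|\mu|+1)},
\]
where $\mu$ runs over the words in $J$.
Let $M$ act on the first tensor factor, and let $\Omega$ be the vector $1$ in the summand of the empty word.
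Let $\ell_j$ be the isometry which maps the summand $\mu$ into the summand $j\mu$ by $\xi\mapsto1\otimes\xi$.
Then
\begin{equation}\label{fock}
\ell_i^*x\ell_j=\delta_{ij}\tau(x),\qquad \ell_i^*x\Omega=0\qquad(x\in M).
\end{equation}
With respect to $\Omega$ the algebras $M$ and $C^*(\ell_j)$, $j\in J$, are free (\cite{Shl}).
Moreover $(\ell_j+\sqrt h)(\ell_j+\sqrt h)^*$ is free Poisson of rate $h$ (\cite[Lecture 13]{NS}).

\begin{lemma}\label{norms}
Let $v_1,\dots,v_k$ be a free family of free Poisson elements of rate $T$ in a tracial von Neumann algebra.
\begin{enumerate}[(i)]
\item $\|\sum_{s\in I}v_s\|\le(1+\sqrt{|I|T})^2$ for all $I\subseteq\{1,\dots,k\}$.
\item $\|\sum_s b_s\otimes(v_s-T)\|_{\min}\le1+2\sqrt{kT}$ for all contractions $b_s$ in any $C^*$-algebra.
\end{enumerate}
The same holds for the family $(v_s^{\op})$.
\end{lemma}
\begin{proof}
The algebra generated by the $v_s$ is a quotient of the one generated by the Fock model with $M=\CC$.
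So we may take $v_s=(\ell_s+\sqrt T)(\ell_s+\sqrt T)^*$.
The row $(\ell_s+\sqrt T)_{s\in I}$ has norm at most $1+\sqrt{|I|T}$, which gives (i).
For (ii), write $v_s-T=\ell_s\ell_s^*+\sqrt T(\ell_s+\ell_s^*)$ and use that the $\ell_s$ have orthogonal ranges.
Finally, $(v_s^{\op})$ is again a free family with the same distributions.
\end{proof}

\section{Stability criteria}

\subsection{Maps into free group factors}

Let $F=\FF_k$, let $\lambda$ be its left regular representation, and let $N=L(F)$.
The representations in the next lemma are those of Pytlik and Szwarc \cite{PS}.
Their continuity in the uniform sense is also used in \cite{BOT}.
We include a short proof.

\begin{lemma}\label{PSlemma}
There are unitary representations $\pi_t$, $0\le t<1$, of $F$ on $\ell^2F$ such that $\pi_0=\lambda$, $\langle\pi_t(g)\delta_e,\delta_e\rangle=t^{|g|}$, and $\sup_g\|\pi_{t'}(g)-\pi_t(g)\|\to0$ as $t'\to t$.
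\end{lemma}
\begin{proof}
For $x\ne y$ let $X_{x,y}$ send $\delta_y$ to $\delta_x$, send $\delta_x$ to $-\delta_y$, and vanish on the other basis vectors.
Write $t=\sin\phi$ and put $\pi_t(s)=\exp(\phi X_{e,s})\lambda(s)$ for each free generator $s$.
The same formula then holds for $s^{-1}$.
If $e=x_0,\dots,x_n=g$ is the geodesic in the Cayley tree, it follows that
\[
\pi_t(g)=U_n\lambda(g),\qquad U_i=\exp(\phi X_{x_0,x_1})\cdots\exp(\phi X_{x_{i-1},x_i}).
\]
Put $\xi_i=U_i\delta_{x_i}$.
As $U_{i-1}$ fixes $\delta_{x_i}$, we have $\xi_i=t\xi_{i-1}+\sqrt{1-t^2}\,\delta_{x_i}$.
Hence $\langle\xi_i,\xi_j\rangle=t^{|i-j|}$, which gives the matrix coefficient.
Furthermore
\[
\frac{dU_n}{d\phi}U_n^*=\sum_{i=1}^nU_{i-1}X_{x_{i-1},x_i}U_{i-1}^*=Y-Y^*,
\]
where $Y\delta_{x_i}=\xi_{i-1}$ for $1\le i\le n$ and $Y$ vanishes on the other basis vectors.
The Gram matrix of the $\xi_i$ gives $\|Y\|^2\le(1+t)/(1-t)$, a bound independent of $g$.
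\end{proof}

The following lemma uses the Connes-Higson construction \cite{CH}.
It is a special case of Shulman's homotopy lifting theorem \cite{Shu}.

\begin{lemma}\label{homlift}
Let $A$ be unital and weakly semiprojective, and let $q\colon D\to P$ be a unital surjective $*$-homomorphism.
Let $\beta_u\colon A\to P$, $0\le u\le1$, be a path of unital $*$-homomorphisms such that $\beta_0$ has a unital lift $\pi$.
Then $\beta_1$ is a point-norm limit of maps $q\circ\psi_m$, where $\psi_m\colon A\to D$ are unital $*$-homomorphisms.
\end{lemma}
\begin{proof}
We may assume that $D$ and $P$ are separable.
Let $(e_m)$ be a quasicentral approximate unit of $I=\ker q$.
In $D_\infty=\prod D/\bigoplus D$ the element $h=(1-e_m)_m$ commutes with $D$ and annihilates $I$.
So $f\otimes d\mapsto f(h)d$ defines a $*$-homomorphism into $D_\infty$ on
\[
C([0,1],D)/C_0((0,1],I)=\{(d,f)\in D\oplus C([0,1],P): f(0)=q(d)\}.
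\]
Compose it with $a\mapsto(\pi(a),(\beta_u(a))_u)$ to get $\gamma\colon A\to D_\infty$.
Since $q$ sends $h$ to $1$, it sends $\gamma(a)$ to the constant sequence $\beta_1(a)$.
Let $(\psi_m)$ be a lift of $\gamma$.
\end{proof}

\begin{lemma}\label{cover}
Let $H$ be separable and $P=N\vn\BB(H)$.
There are an injective von Neumann algebra $W$ containing $\BB(H)$ unitally, a $C^*$-algebra $\BB(H)\subseteq D\subseteq W$, and a ucp map $Q\colon W\to P$ such that $Q|_D$ is a surjective $*$-homomorphism and $Q(b)=1\otimes b$ for $b\in\BB(H)$.
\end{lemma}
\begin{proof}
Since $F$ is residually finite, $N$ embeds in a tracial ultraproduct $\prod_\omega\matrM{k_n}$.
The quotient map followed by $E_N$ is a ucp map $\prod\matrM{k_n}\to N$.
Apply it to the matrix entries with respect to a basis of $H$.
This gives a ucp map $Q$ from $W=\prod(\matrM{k_n}\otimes\BB(H))$ to $P$.
Its multiplicative domain $D$ contains the constant copy of $\BB(H)$.

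Let $u=[u_{ij}]\in P$ be unitary, and choose sequences $(u_{ij,n})_n$ representing the entries.
For each $m$, represent the $m\times m$ corner of $u$ by a sequence of contractions $(Y^m_n)_n$.
The set
\[
U_m=\{n\ge m:\|(Y^m_n)_{ij}-u_{ij,n}\|_2<1/m\text{ for all }i,j\le m\}
\]
belongs to $\omega$.
Put $Y_n=Y_n^m$ for the largest $m$ with $n\in U_m$, and $Y_n=0$ if there is none.
Then $Y=(Y_n)$ is a contraction with $Q(Y)=u$.
Thus $1=u^*u\le Q(Y^*Y)\le1$, and likewise $Q(YY^*)=1$.
So $Y\in D$, and $Q(D)=P$.
\end{proof}

\begin{theorem}\label{criterion}
Let $A$ be a separable, unital, weakly semiprojective $C^*$-algebra.
Then every ucp map $\theta\colon A\to L(\FF_k)$ is extendible.
\end{theorem}
\begin{proof}
By Kasparov's version of the Stinespring theorem (\cite{Ka}) there are a separable Hilbert space $H_1$, a unital $*$-homomorphism $\alpha\colon A\to N\vn\BB(H_1)$ and a vector state $\omega_\xi$ with $\theta=(\id\otimes\omega_\xi)\circ\alpha$.

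Define unitaries on $\ell^2F\otimes\ell^2F$ by $V_t(\delta_g\otimes\eta)=\delta_g\otimes\pi_t(g)\eta$.
By Lemma \ref{PSlemma} they depend on $t$ continuously in norm.
The map $\Theta_t(x)=V_t(x\otimes1)V_t^*$ sends $\lambda(g)$ to $\lambda(g)\otimes\pi_t(g)$.
So it is a normal $*$-homomorphism $N\to N\vn\BB(\ell^2F)$.
With $H=\ell^2F\otimes H_1$ we obtain a path
\[
\alpha_t=(\Theta_t\otimes\id)\circ\alpha\colon A\to P=N\vn\BB(H),\qquad0\le t<1.
\]

The unitary $U(\eta\otimes\delta_g)=\lambda(g)\eta\otimes\delta_g$ belongs to $N\vn\BB(\ell^2F)$, and $\Theta_0(x)=U(1\otimes x)U^*$.
The unitary group of a von Neumann algebra is norm path connected.
Therefore each $\alpha_t$ is joined by a path to a $*$-homomorphism with values in $1\otimes\BB(H)$.
That $*$-homomorphism lifts to the algebra $D$ of Lemma \ref{cover}.
By Lemma \ref{homlift}, $\alpha_t$ is a limit of maps $Q\circ\psi_m$.
These factor through the injective algebra $W$, so $\alpha_t$ is extendible.

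It follows that $(\id\otimes\omega_{\delta_e\otimes\xi})\circ\alpha_t=m_t\circ\theta$ is extendible, where $m_t$ is the normal ucp map with $m_t(\lambda(g))=t^{|g|}\lambda(g)$.
As $t\to1$ we have $m_t\to\id$ point-ultraweakly.
Hence $\theta$ is extendible.
\end{proof}

\subsection{Free percolation}

To use Theorem \ref{criterion} we need maps into $L(\FF_k)$ from algebras which may contain nothing free.
We construct a free family that is correlated with given elements $a_1,\dots,a_k$.
The family is a sum of many small increments, each normalized by what the earlier increments reveal about the $a_s$.
This is the idea of innovations from filtering theory.
The main estimate says that little is revealed.
It is modelled on the cumulant bound of Schramm and Wein \cite{SW} in classical statistics.

Below $\bar a$ denotes $a$ as an element of the complex conjugate algebra.

\begin{theorem}\label{percolation}
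Let $a_1,\dots,a_k$ be self-adjoint contractions in a tracial von Neumann algebra $(M,\tau)$.
Let $r>0$ satisfy $r\ge\|\sum_sa_s\otimes\bar a_s\|_{\min}$, and put $T=1/(512r)$.
Then there are a normal trace preserving ucp map $\theta\colon M\to L(\FF_k)$ and a free family $v_1,\dots,v_k\in L(\FF_k)$ of free Poisson elements of rate $T$ such that
\[
\sum_{s=1}^k\tau\bigl(\theta(a_s)(v_s-T)\bigr)\ge\frac T3\sum_{s=1}^k\|a_s\|_2^2-\frac13.
\]
\end{theorem}
\begin{proof}
Fix an integer $m\ge T$, and put $h=T/m$ and $J=\{1,\dots,mk\}$.
For $j\in J$ let $s(j)\in\{1,\dots,k\}$ be congruent to $j$ modulo $k$.
Let $M_m$ be the tracial free product of $M$ with free Poisson elements $w_j$, $j\in J$, of rate $h$.
Put
\[
d_j=2+a_{s(j)},\qquad o_j=d_j^{1/2}w_jd_j^{1/2},\qquad B_j=W^*(1,o_1,\dots,o_j),\qquad B=B_{mk}.
\]
Note that $1\le d_j\le3$.

\medskip
\noindent\textbf{Claim 1:} $\sum_s\|E_B(a_s)\|_2^2\le1/T$.

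\medskip
\noindent\textbf{Proof of Claim 1:}
We use the Fock model $w_j=(\ell_j+\sqrt h)(\ell_j+\sqrt h)^*$ of Section \ref{poisson}.
Put
\[
L_j=d_j^{1/2}\ell_jd_j^{1/2},\quad R_j=d_j^{-1/2}\ell_jd_j^{-1/2},\quad A_j=d_j^{-1/2}\ell_j^*d_j^{1/2},\quad z_j=L_j+\sqrt h\,d_j.
\]
Then $o_j=z_j(A_j+\sqrt h)$.
By (\ref{fock}), for $x\in M$,
\begin{equation}\label{relations}
R_i^*xL_j=\delta_{ij}\tau(x),\qquad A_ixL_j=\delta_{ij}\tau(xd_j),\qquad A_ix\Omega=0.
\end{equation}
For a word $\nu=\nu_1\cdots\nu_n$ in $J$ write $z_\nu=z_{\nu_1}\cdots z_{\nu_n}$, and define $d_\nu$ and $R_\nu$ likewise.
Splitting at the first factor $L$ gives
\[
z_\nu=h^{n/2}d_\nu+\sum_{p=1}^nh^{(p-1)/2}d_{\nu_1}\cdots d_{\nu_{p-1}}L_{\nu_p}z_{\nu_{p+1}}\cdots z_{\nu_n}.
\]
So by (\ref{relations}) the span $\mathcal Z$ of the vectors $z_\nu\Omega$ is invariant under each $A_i$, and hence under each $o_j$.
In particular $y\Omega\in\mathcal Z$ for every polynomial $y$ in the $o_j$.

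A set $I$ of positions in $\nu$ determines a subword $\nu|_I$ and $|I|+1$ possibly empty gaps, which are the intervals before, between and after those positions.
Let $g(\nu,I)$ be the product of the numbers $\tau(d_\gamma)$ over the gaps $\gamma$.
Expanding $z_\nu$ completely and using (\ref{relations}), we get
\begin{equation}\label{dual}
\langle z_\nu\Omega,R_\mu\Omega\rangle=h^{(|\nu|-|\mu|)/2}\sum_{I:\ \nu|_I=\mu}g(\nu,I).
\end{equation}
Write $\kappa(a_s;\mu)=\kappa_{p+1}(a_s,d_{\mu_1},\dots,d_{\mu_p})$, where $p=|\mu|$.
The moment-cumulant formula, summed according to the block containing $a_s$, reads
\begin{equation}\label{mc}
\tau(a_sd_\nu)=\sum_I\kappa(a_s;\nu|_I)\,g(\nu,I).
\end{equation}
Consider the series
\[
\zeta_s=\sum_\mu h^{|\mu|/2}\,\overline{\kappa(a_s;\mu)}\,R_\mu\Omega,
\]
whose convergence we check in a moment.
By (\ref{dual}) and (\ref{mc}),
\[
\langle z_\nu\Omega,\zeta_s\rangle=h^{|\nu|/2}\tau(a_sd_\nu)=\langle z_\nu\Omega,a_s\Omega\rangle.
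\]
Hence $\tau(a_sy)=\langle y\Omega,\zeta_s\rangle$ for every polynomial $y$ in the $o_j$.
It follows that $\|E_B(a_s)\|_2\le\|\zeta_s\|$.

The vector $R_\mu\Omega$ lies in the summand $\mu$ of $\mathcal F$ and has norm at most $1$.
Cumulants of order at least two do not change when constants are added, and each value of $s(j)$ occurs $m$ times.
Thus
\begin{equation}\label{zeta}
\sum_s\|\zeta_s\|^2\le\sum_{n\ge1}T^{n-1}\sum_{s_1,\dots,s_n}|\kappa_n(a_{s_1},\dots,a_{s_n})|^2.
\end{equation}
For every $p$ we have
\[
\sum_{s_1,\dots,s_p}|\tau(a_{s_1}\cdots a_{s_p})|^2=(\tau\otimes\bar\tau)\Bigl(\bigl(\textstyle\sum_sa_s\otimes\bar a_s\bigr)^p\Bigr)\le r^p.
\]
So for $\sigma\in NC(n)$ the product of moments $\tau_\sigma[a_{s_1},\dots,a_{s_n}]$ has $\ell^2$-norm at most $r^{n/2}$ as a function of $(s_1,\dots,s_n)$.
Now $\kappa_n=\sum_\sigma\mathrm{Moeb}(\sigma,1_n)\tau_\sigma$ is a sum of at most $4^n$ terms, with coefficients bounded by $4^n$.
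Therefore (\ref{zeta}) is at most
\[
\sum_{n\ge1}T^{n-1}(256r)^n=512r=1/T.
\]
This proves Claim 1.

\medskip
We now normalize the increments.
Put
\[
c_j=E_{B_{j-1}}(d_j),\qquad b_j=d_j^{1/2}c_j^{-1/2},\qquad\Delta_j=b_j^*w_jb_j=c_j^{-1/2}o_jc_j^{-1/2}\in B_j.
\]
Then $1\le c_j\le3$ and $\|b_j\|^2\le3$.
The element $w_j$ is free from the algebra generated by $M$ and $B_{j-1}$, which contains $b_j$.
Also
\begin{equation}\label{normalized}
\tau(b_jXb_j^*)=\tau(X)\qquad(X\in B_{j-1}).
\end{equation}
Let $x_s^{(j)}$ be the sum of the $\Delta_i$ with $i\le j$ and $s(i)=s$, and let $x_s=x_s^{(mk)}$.

\medskip
\noindent\textbf{Claim 2:} $\sum_s\tau(a_s(x_s-T))\ge\frac T3\sum_s\|a_s\|_2^2-\frac13$.

\medskip
\noindent\textbf{Proof of Claim 2:}
Fix $j$, and write $a=a_{s(j)}$, $c=c_j$ and $e=d_j-c=a-E_{B_{j-1}}(a)$.
By freeness, and because $e$ is orthogonal to $B_{j-1}$,
\[
\tau(a\Delta_j)=h\,\tau(ac^{-1/2}d_jc^{-1/2})=h\,\tau(a)+h\,\tau(ec^{-1/2}ec^{-1/2}).
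\]
The last trace is at least $\frac13\|e\|_2^2\ge\frac13(\|a\|_2^2-\|E_B(a)\|_2^2)$.
Sum over $j$ and apply Claim 1.

\medskip
\noindent\textbf{Claim 3:} As $m\to\infty$, the joint moments of $x_1,\dots,x_k$ converge to those of a free family of free Poisson elements of rate $T$.

\medskip
\noindent\textbf{Proof of Claim 3:}
Define $y_s^{(j)}$ in the same way as $x_s^{(j)}$, but with every $b_i$ replaced by $1$.
These are free Poisson elements of rate at most $T$, and $(y_s^{(mk)})_s$ has exactly the required distribution.
We show by induction on $n$ that
\begin{equation}\label{induction}
\tau(\gamma(x^{(j)}))-\tau(\gamma(y^{(j)}))=O(h)
\end{equation}
for all monomials $\gamma$ of degree at most $n$.
Here and below the constants may depend on $n,k,T$, but not on $j$ or $m$.
The case $n=0$ is trivial.

Let $\gamma$ have degree $n$.
The difference $\tau(\gamma(x^{(j)}))-\tau(\gamma(x^{(j-1)}))$ is a sum over the non-empty sets of occurrences of the letter $s(j)$ in $\gamma$.
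After a cyclic permutation, a set of size $l$ contributes
\[
\tau(\Delta_jX_1\cdots\Delta_jX_l)=\sum_{\sigma\in NC(l)}h^{|\sigma|}\,\tau_{K(\sigma)}[b_jX_1b_j^*,\dots,b_jX_lb_j^*].
\]
Here the $X_i$ are monomials in $x^{(j-1)}$ of total degree $n-l$, and $K(\sigma)$ is the Kreweras complement (\cite[Theorem 14.4]{NS}).
By (\ref{normalized}) the one-block partition contributes $h\prod_i\tau(X_i)$.
The other partitions contribute $O(h^2)$ by H\"older's inequality, since the positive elements $x_s^{(j-1)}$ have bounded moments of order less than $n$ by induction.

The same expansion holds for $y$.
By induction the two leading terms differ by $O(h^2)$.
Summing over at most $mk=kT/h$ values of $j$ gives (\ref{induction}).
This proves Claim 3.

\medskip
Let $f(t)=\min(t,(1+\sqrt T)^2)$.
It is the identity on the support of the limit distribution, so Claim 3 gives $\|x_s-f(x_s)\|_p\to0$ for all $p<\infty$.
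Thus the bounded sequences $(f(x_s))_m$ define a free family $(v_s)$ of free Poisson elements of rate $T$ in a tracial ultraproduct $\prod_\omega M_m$.
This ultraproduct contains $M$, and Claim 2 holds with $v_s$ in place of $x_s$.

Each $W^*(1,v_s)$ has a trace preserving embedding in $L(\ZZ)$.
Hence their free product $W^*(1,v_1,\dots,v_k)$ has one in $L(\FF_k)$.
Let $\theta$ be the restriction to $M$ of the expectation onto this free product, followed by the embedding.
\end{proof}

\subsection{Subgroups of finite index}

Our last criterion concerns full group $C^*$-algebras.
It extends the Fredholm index argument of \cite[Theorem 3.14]{ESS} beyond virtually abelian groups.
We first need a variant of the classical proof of Jordan's theorem.

\begin{lemma}\label{jordan}
Let $u,v$ be unitary matrices with $\|u-1\|,\|v-1\|<1/4$.
If the group they generate contains no copy of $\FF_2$, then $uv=vu$.
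\end{lemma}
\begin{proof}
By the Tits alternative (\cite{Ti}) the group is virtually solvable.
So the identity component $L^0$ of its closure is a torus.
Conjugation by $u$ permutes the weight projections of $L^0$, and moves each by less than $1$.
Hence it fixes them, and $u$ commutes with $L^0$.

Put $v_0=v$ and $v_{j+1}=uv_ju^{-1}v_j^{-1}$.
Then $\|v_{j+1}-1\|\le\frac12\|v_j-1\|$.
So $v_j\in L^0$ for large $j$, and then $v_{j+1}=1$.
Now suppose that $u$ commutes with $v_{j+1}$, and hence with $v_juv_j^{-1}$.
For a spectral projection $p$ of $u$, the projections $p$ and $v_jpv_j^{-1}$ commute and are at distance less than $1$.
They are therefore equal, so $u$ commutes with $v_j$.
Downward induction finishes the proof.
\end{proof}

\begin{proposition}\label{betti}
Let $G$ be weakly $C^*$-stable and let $K$ be a subgroup of finite index.
If $a,b\in K$ are linearly independent in $H_1(K;\QQ)$, then $\langle a,b\rangle$ contains a copy of $\FF_2$.
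\end{proposition}
\begin{proof}
Suppose not.
After passing to the normal core of $K$ and to powers of $a$ and $b$, we may assume that $K$ is normal.
Choose homomorphisms $f_1,f_2\colon K\to\RR$ with $f_1(a)=f_2(b)=1$ and $f_1(b)=f_2(a)=0$.
For $z=x+iy\in\CC$ put $f_z=xf_1+yf_2$ and $\pi_z=\Ind_K^Ge^{if_z}$.
We realize $\pi_z$ on $\CC^n$ using coset representatives $g_1=e,\dots,g_n$.
Define real linear maps $L_q\colon\CC\to\CC$ by
\[
L_qz=f_z(g_q^{-1}ag_q)+if_z(g_q^{-1}bg_q).
\]
Then $L_1=\id$.
Choose $p\in\CC$ near $0$, and a closed disc $\DD$ with centre $p$ and radius $\eta>0$, such that $|L_qz|<1/8$ on $\DD$ for all $q$, and $p\notin L_q\DD$ whenever $L_q\ne\id$.
For $z\in\DD$ the unitaries $\pi_z(a),\pi_z(b)$ are within $1/8$ of $1$, and
\begin{equation}\label{logs}
-i\log\pi_z(a)+\log\pi_z(b)=\diag(L_1z,\dots,L_nz).
\end{equation}

Let $S_m$ be the universal unital $C^*$-algebra of a contraction $y$ with $\|y^*y-yy^*\|\le1/m$.
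It is residually finite-dimensional (RFD), cf.\ \cite{LS}.
Indeed, represent it faithfully on a separable space and let $(e_j)$ be a quasicentral approximate unit of finite rank operators.
After multiplication by scalars tending to $1$, the operators $e_j^{1/2}ye_j^{1/2}$ satisfy the relations and converge $*$-strongly to $y$.

The assignment $z\mapsto(p+\eta y)_m$ defines a map $C(\DD)\to\prod S_m/\bigoplus S_m$.
So the family $(\pi_z)$ gives a $*$-homomorphism $C^*(G)\to\prod\matrM n(S_m)/\bigoplus\matrM n(S_m)$.
Let $(\psi_m)$ be a lift.
For large $m$ the unitaries $\psi_m(a),\psi_m(b)$ are within $1/4$ of $1$.
They commute, by Lemma \ref{jordan} applied in every finite-dimensional representation of $\matrM n(S_m)$.
Hence $X_m=-i\log\psi_m(a)+\log\psi_m(b)$ is normal.
By (\ref{logs}),
\[
\|X_m-\diag_q(L_q(p+\eta y))\|\to0,
\]
where a map $z\mapsto\alpha z+\beta\bar z$ is applied to an operator $w$ as $\alpha w+\beta w^*$.

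Represent $S_m$ by sending $y$ to the weighted shift with weights $\min(1,\sqrt{j/m})$, $j\ge1$.
In the Calkin algebra $X_m-p$ then converges to the Toeplitz operator with symbol $\diag_q(L_q(p+\eta\zeta)-p)$, $|\zeta|=1$.
This symbol is invertible.
Its entries with $L_q\ne\id$ have winding number $0$, and the remaining ones, which include the first, have winding number $1$.
So for large $m$ the normal operator $X_m-p$ is Fredholm of non-zero index, which is impossible.
\end{proof}

\section{Classes of groups and algebras}

\subsection{Non-amenable groups}

The next lemma replaces exactness, which general groups lack.
The splitting in its proof is the Littlewood decomposition familiar from work on unitarizability, see \cite{GGMT}.

\begin{lemma}\label{sparse}
Let $g_1,\dots,g_k\in G$, with repetitions allowed, and put $r=\|\sum_s\lambda(g_s)\|$.
Let $v_1,\dots,v_k$ be a free family of free Poisson elements of rate $T\le1/r$ in a tracial von Neumann algebra $N$.
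Then in $\BB(\ell^2G)\otimes_{\max}N^{\op}$ we have
\[
\Bigl\|\sum_s\lambda(g_s)\otimes v_s^{\op}\Bigr\|\le4(1+\sqrt{kT}).
\]
\end{lemma}
\begin{proof}
Form the bipartite multigraph on two copies of $G$ which has, for each $x$ and $s$, an edge from $x$ in the first copy to $g_sx$ in the second.
The number of edges between finite sets $E$ and $E'$ is
\[
\Bigl\langle\sum_s\lambda(g_s)1_E,1_{E'}\Bigr\rangle\le\frac r2(|E|+|E'|).
\]
So every non-empty finite subgraph has a vertex of degree at most $r$.
Removing such vertices one at a time assigns each edge of the subgraph to one of its endpoints, with at most $r$ edges assigned to any vertex.
By compactness the whole graph has such an assignment.
This gives projections $p_s,q_s\in\ell^\infty(G)$ with
\[
\lambda(g_s)=\lambda(g_s)p_s+q_s\lambda(g_s),\qquad\sum_sp_s\le r,\qquad\sum_sq_s\le r.
\]

We drop the superscript $\op$.
Since $\lambda(g_s)p_s\otimes v_s=(\lambda(g_s)\otimes v_s^{1/2})(p_s\otimes v_s^{1/2})$, we have
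\[
\Bigl\|\sum_s\lambda(g_s)p_s\otimes v_s\Bigr\|\le\Bigl\|\sum_sv_s\Bigr\|^{1/2}\Bigl\|\sum_sp_s\otimes v_s\Bigr\|^{1/2}.
\]
Cutting by the atoms of the algebra generated by the $p_s$ writes $\sum_sp_s\otimes v_s$ as a direct sum of elements $\sum_{s\in I}v_s$ with $|I|\le r$.
By Lemma \ref{norms}(i) the right-hand side is therefore at most $2(1+\sqrt{kT})$.
The terms $q_s\lambda(g_s)\otimes v_s$ are treated in the same way.
\end{proof}

\begin{theorem}\label{nonamenable}
Let $G$ be a countable non-amenable group.
Then $C^*_r(G)$ is not weakly semiprojective.
More generally, let $A$ be a separable $C^*$-algebra containing $C^*_r(G)$ unitally, and suppose that the inclusion $C^*_r(G)\subseteq L(G)$ extends to a ucp map $E\colon A\to L(G)$.
Then $A$ is not weakly semiprojective.
\end{theorem}
\begin{proof}
By Kesten's criterion there is a finite set $S\subseteq G$ with $\|\sum_{g\in S}\lambda(g)\|<|S|$.
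Let $g_1,\dots,g_k$ list the $k=|S|^j$ products of $j$ elements of $S$.
Put $r=\|\sum_s\lambda(g_s)\|$ and $T=1/(512r)$.
Then $kT\to\infty$ as $j\to\infty$.

Let $a_s=\re\lambda(g_s)$.
Then $\|a_s\|_2^2\ge1/2$ and $\tau(a_s)\ge0$.
For any contractions $c_s$ we have $\|\sum_s\lambda(g_s)\otimes c_s\|_{\min}\le r$, as one sees by replacing a vector valued function on $G$ by its pointwise norm.
Taking $c_s=\bar a_s$ and real parts gives $\|\sum_sa_s\otimes\bar a_s\|_{\min}\le r$.
Let $\theta\colon L(G)\to L(\FF_k)$ and $(v_s)$ be given by Theorem \ref{percolation}.
Since $\theta$ preserves the trace,
\[
\re\sum_s\tau\bigl(\theta(\lambda(g_s))v_s\bigr)\ge\sum_s\tau\bigl(\theta(a_s)(v_s-T)\bigr)\ge\frac{kT}6-\frac13.
\]

Suppose that $A$ is weakly semiprojective.
By Theorem \ref{criterion}, $\theta\circ E$ is extendible.
Hence so is its restriction $\theta|_{C^*_r(G)}$, which thus extends to $\BB(\ell^2G)$.
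Now (\ref{state}) and Lemma \ref{sparse} give
\[
\frac{kT}6-\frac13\le4(1+\sqrt{kT}).
\]
This fails for large $j$.
\end{proof}

The second statement applies to $B\rtimes_rG$ whenever $B$ is separable and unital and has a $G$-invariant state.

\begin{remark}
The last problem of \cite{ESS} also mentions matricial semiprojectivity, which is of a different nature.
For non-amenable $G$ the algebra $C^*_r(G)$ has no non-zero finite-dimensional representations.
So it has that property exactly when every $*$-homomorphism into $\prod\matrM{k_n}/\bigoplus\matrM{k_n}$ is zero, that is, when there is nothing to lift.
\end{remark}

\subsection{Amenable groups}

We use the stable uniqueness theorem of Dadarlat and Eilers \cite{DE} in the following form.
Let $A$ be separable and unital, and let $\pi,\pi'\colon A\to\matrM d$ be unital representations with the same class in $KK(A,\CC)$.
Let $\gamma$ be a faithful unital representation of infinite multiplicity on a separable space.
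Then there are unitaries $u_n$, each a scalar plus a compact operator, such that
\begin{equation}\label{uniqueness}
\|u_n(\pi\oplus\gamma)(a)u_n^*-(\pi'\oplus\gamma)(a)\|\to0\qquad(a\in A).
\end{equation}

\begin{theorem}\label{amenable}
A countable amenable group is $C^*$-stable if and only if it is virtually cyclic.
\end{theorem}
\begin{proof}
Virtually cyclic groups are $C^*$-stable by \cite[Theorem 3.7]{ESS}.
Conversely, let $G$ be amenable and let $A=C^*(G)$ be semiprojective.
The algebra $A$ is nuclear, satisfies the UCT (\cite{Tu}), and is quasidiagonal (\cite{TWW}).
Hence it is RFD by \cite[Proposition 2.8]{ESS}.

By Proposition \ref{betti}, $\dim H_1(K;\QQ)\le1$ for every subgroup $K$ of finite index.
If $K'\subseteq K$ has finite index, then $H_1(K';\QQ)\to H_1(K;\QQ)$ is onto.
So we can choose a normal $K$ of finite index for which the dimension is maximal.
Let $K_0$ be the kernel of $K\to H_1(K;\QQ)$.
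It is normal in $G$.

\medskip
\noindent\textbf{Claim 1:} If $(\phi_t)$ is a path of finite-dimensional unitary representations of $G$, then $\Tr\phi_t(g)$ is constant for each $g\in K_0$.

\medskip
\noindent\textbf{Proof of Claim 1:}
Let $\phi$ be a finite-dimensional unitary representation.
The Tits alternative in characteristic zero needs no finite generation.
So $\phi(G)$ is virtually solvable and, being unitary, virtually abelian.
Choose $K'\subseteq K$ of finite index with $\phi(K')$ abelian.
By maximality $H_1(K';\QQ)\to H_1(K;\QQ)$ is injective.
Hence any power of $g$ that lies in $K'$ is torsion in the abelianization of $K'$, and so $\phi(g)$ has finite order.
Thus the continuous function $t\mapsto\Tr\phi_t(g)$ has countable range, and is constant.

\medskip
\noindent\textbf{Claim 2:} $K_0$ is finite.

\medskip
\noindent\textbf{Proof of Claim 2:}
Suppose not.
The finite-dimensional representations of $G$ separate the points of the infinite-dimensional algebra $C^*(K_0)\subseteq A$.
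So infinitely many irreducible representations of $K_0$ occur in them.
By linear independence of characters, the functions $\Tr\phi|_{K_0}$ span an infinite-dimensional space.
On the other hand $KK(A,\CC)$ is finitely generated by Lemma \ref{fg}.
Take more representations than its rank, with independent characters on $K_0$, and a non-trivial integer relation between their classes.
The two sides of the relation are finite-dimensional representations $\pi,\pi'$ with
\[
[\pi]=[\pi']\in KK(A,\CC),\qquad\Tr\pi|_{K_0}\ne\Tr\pi'|_{K_0}.
\]
They have the same dimension, since they agree on $[1]\in K_0(A)$.

Apply (\ref{uniqueness}) with $\gamma$ a direct sum of finite-dimensional representations.
The projections onto large finite subsums almost commute with $u_n$.
Cutting down and taking polar parts, we get finite subsums $\gamma_n$ and unitary matrices $u_n'$ for which (\ref{uniqueness}) still holds.
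By Lemma \ref{paths}, for large $n$ a conjugate of $\pi\oplus\gamma_n$ is joined by a path to $\pi'\oplus\gamma_n$.
This contradicts Claim 1, and proves Claim 2.

\medskip
The group $K/K_0$ embeds in $\QQ$.
If it is trivial, then $G$ is finite.
Otherwise let $C$ be the centralizer of $K_0$ in $K$.
It is normal and of finite index in $G$.
It is abelian, because it is a central extension of a locally cyclic group.
Its torsion subgroup is $C\cap K_0$.
So the $|K_0|$-th powers of elements of $C$ form a normal subgroup $\Lambda$ of finite index in $G$ which embeds in $\QQ$.
We write $\Lambda$ additively and assume $\ZZ\subseteq\Lambda\subseteq\QQ$.
The action of $G$ on $\Lambda$ factors through a finite group, so it is by signs.

Suppose that $\Lambda$ is not cyclic.
Write it as an increasing union of cyclic groups $\Lambda_j\supseteq\ZZ$, and choose non-trivial characters $\chi_j$ of $\Lambda$ which are trivial on $\Lambda_j$.
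The representations $\Ind_\Lambda^G\chi_j$ converge pointwise to the regular representation of $G/\Lambda$.
By Lemma \ref{paths}, for large $j$ there is a path $(\phi_t)$ from that representation to $\Ind_\Lambda^G\chi_j$ along which $\phi_t(1)$ stays within distance $1$ of the identity.
Then
\[
\rho_t(x)=\phi_t(x)\exp(-x\log\phi_t(1)),\qquad x\in\Lambda,
\]
is a path of unitary representations of the torsion group $\Lambda/\ZZ$.
So its character is constant in $t$.
As $\rho_0$ is trivial, so is $\rho_1$.
But $\phi_1(1)$ is the identity, so $\rho_1=\phi_1|_\Lambda$ contains $\chi_j$.
This contradiction shows that $\Lambda$ is cyclic.
\end{proof}

The full and reduced algebras of an amenable group coincide, so Theorems \ref{nonamenable} and \ref{amenable} give the classification.

\begin{corollary}
Let $G$ be a countable group.
Then $C^*_r(G)$ is semiprojective if and only if $G$ is virtually cyclic.
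\end{corollary}

\subsection{Exact $C^*$-algebras}

We need the following criterion of Connes and Haagerup (\cite[Lemma 2.2]{Ha}).
If a finite von Neumann algebra is not injective, then it has a non-zero direct summand containing unitaries $u_1,\dots,u_l$ with $\|\sum_iu_i\otimes\bar u_i\|_{\min}<l$.

\begin{theorem}\label{exact}
Every separable, exact, weakly semiprojective $C^*$-algebra is nuclear.
\end{theorem}
\begin{proof}
Let $A$ be such an algebra.
We may assume that it is unital.
Suppose that $A$ is not nuclear.
Then $A^{**}$ is not injective, so $A$ has a cyclic representation $\pi$ for which $\pi(A)''$ is not injective.

By Takesaki duality (\cite{Ta}) there is an action $\beta$ of $\RR$ on a semifinite von Neumann algebra $M_1$ such that
\[
P:=\pi(A)''\vn\BB(L^2\RR)\cong M_1\rtimes_\beta\RR.
\]
Crossed products by $\RR$ preserve injectivity, so $M_1$ is not injective.
The projections of finite trace increase to $1$, so some corner of finite trace is not injective either.
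By the criterion above there are a tracial corner $M=zM_1z$ and unitaries $u_1,\dots,u_l\in M$ with $\rho:=\|\sum_iu_i\otimes\bar u_i\|_{\min}<l$.

Let $a_1,\dots,a_k$ be the real and imaginary parts of the $l^j$ products of $j$ of these unitaries, so that $k=2l^j$.
Then
\[
\sum_s\|a_s\|_2^2=\frac k2,\qquad\sum_sa_s\otimes\bar a_s=\re\Bigl(\bigl(\textstyle\sum_iu_i\otimes\bar u_i\bigr)^j\Bigr).
\]
Apply Theorem \ref{percolation} with $r=\rho^j$.
As $kT\to\infty$ with $j$, for large $j$ we obtain a normal ucp map $\theta\colon M\to N=L(\FF_k)$ and elements $v_s$ with
\begin{equation}\label{violation}
\sum_s\tau\bigl(\theta(a_s)(v_s-T)\bigr)\ge\frac{kT}6-\frac13>1+2\sqrt{kT}.
\end{equation}

We transfer this strict inequality to a matrix algebra over $A$.
Realize the crossed product inside $M_1\vn\BB(L^2\RR)$, where $a\in M_1$ appears as the function $\hat a(t)=\beta_{-t}(a)$.
Slicing by a unit vector supported near $0$ and compressing by $z$ gives a normal ucp map $\Phi\colon P\to M$.
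If the support is small, then $\Phi(\hat a_s)$ is ultraweakly close to $a_s$, and (\ref{violation}) persists for $\Phi(\hat a_s)$.

Now choose a weakly dense unital copy of the CAR algebra in $\BB(L^2\RR)$.
The unital subalgebras $\pi(A)\otimes\matrM{2^n}$ then have weakly dense union in $P$.
By the Kaplansky density theorem we find $n$, self-adjoint contractions $b_s\in A_n=\matrM{2^n}(A)$, and a ucp map $\theta'\colon A_n\to N$ such that
\[
\sum_s\tau\bigl(\theta'(b_s)(v_s-T)\bigr)>1+2\sqrt{kT}.
\]

The algebra $A_n$ is weakly semiprojective, so $\theta'$ is extendible by Theorem \ref{criterion}.
As $A_n$ is exact, its inclusion in $\BB(H)$ is nuclear.
Hence $\theta'$ is nuclear, and the state (\ref{state}) defined by $\theta'$ is continuous on $A_n\otimes_{\min}N^{\op}$.
This contradicts Lemma \ref{norms}(ii).
\end{proof}

\section{Open questions}

\begin{enumerate}
\item Is a non-amenable $C^*$-stable group necessarily virtually free?\\[3mm]
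\emph{This is what remains of the first problem of \cite{ESS}. Theorem \ref{criterion} does not decide it, because our upper bounds use either exactness or the regular representation. Proposition \ref{betti} does apply to all groups.}

\item Is a finitely generated, amenable, weakly $C^*$-stable group virtually cyclic?\\[3mm]
\emph{Finite generation is needed, since the countable direct sum of copies of $\ZZ/2$ is weakly $C^*$-stable (\cite{ST}). The proof of Theorem \ref{amenable} uses only weak stability up to and including Claim 1.}

\item Is every simple weakly semiprojective $C^*$-algebra nuclear?\\[3mm]
\emph{By Theorems \ref{nonamenable} and \ref{exact}, a counterexample can be neither exact nor a reduced group $C^*$-algebra.}
\end{enumerate}

\end{document}
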